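\documentclass[a4paper,11pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\setkomafont{title}{\mdseries\scshape}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\per}{\mathbf{p}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\MT}{MT}

\begin{document}
\title{A new auxiliary function, which proves the algebraic independence of
normalized CM periods and Gamma values and applies to the perimeter of the ellipse}
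\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\paragraph{\S1}
In his memoir on the perimeter of the ellipse (E448, \textit{Novi Comment.\ Petrop.}\ 18, 1774), Euler expands the quadrant in a series, writes the sum as a quotient of two integrals, and reduces one of them, a Beta value, to $\pi$. Behind such computations lies the question of which of these quantities can be expressed through the others.

Schneider proved that the perimeter of an ellipse with algebraic axes is transcendental, as are the nontrivial Beta values at rational points (\textit{Math.\ Ann.}\ 113, 1937; \textit{J.\ reine angew.\ Math.}\ 183, 1941). The linear relations among such numbers are known (Wolfart and W\"ustholz, \textit{Math.\ Ann.}\ 273, 1985; Huber and W\"ustholz, arXiv:1805.10104). As for algebraic relations, Grothendieck's conjecture predicts that the periods of an abelian variety $A$ over $\Qb$ have transcendence degree $\dim\MT(A)$, the dimension of the Mumford--Tate group. Deligne proved that this is an upper bound. Chudnovsky proved the lower bound $2$, and with it the independence of $\pi$ and $\Gamma(\frac14)$, and of $\pi$ and $\Gamma(\frac13)$ (\textit{Contributions to the theory of transcendental numbers}, 1984). Nesterenko added an exponential to each pair (\textit{Sb.\ Math.}\ 187, 1996). By the work of Vasil'ev and Grinspan, two of $\pi,\Gamma(\frac15),\Gamma(\frac25)$ are independent (\textit{Math.\ Notes} 60, 1996; \textit{J.\ Number Theory} 94, 2002).

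To my knowledge, no abelian variety over $\Qb$ has been shown to have three algebraically independent periods; see Tosi (arXiv:2309.02800) and Gao and Ullmo (arXiv:2411.12249). The recent determination of irrationality exponents, for $\pi$ by OpenAI (preprint, September 2026) and for CM elliptic periods by G.~V. and D.~V.~Chudnovsky (arXiv:2610.31112), concerns one number at a time. Over function fields, by contrast, all relations among geometric Gamma values are known (Anderson, Brownawell and Papanikolas, \textit{Ann.\ of Math.}\ 160, 2004).

\paragraph{\S2}
We shall prove that \textit{for every abelian variety $A$ over $\Qb$ with complex multiplication, the periods divided by $\sqrt\pi$ have transcendence degree exactly $\dim\MT(A)-1$}, as Grothendieck's conjecture predicts. The precise theorem is in \S21. Among its consequences are these.
\begin{itemize}
\item The numbers $\Gamma(a)/\sqrt{2\pi}$ with $a\in\Q\setminus\Z$ have no algebraic dependences except those forced by the functional equations of $\Gamma$. This is the conjecture of Rohrlich and Lang for these normalized values.
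\item $\Gamma(a)$ is transcendental for all rational $a$ between $0$ and $1$, with at most one exception.
\item For ellipses with complex multiplication by different fields, the quotients (perimeter)$^2$/(area) are algebraically independent.
\end{itemize}
For the periods themselves we obtain the lower bound $\dim\MT(A)-1$. The missing unit would be the independence of $\pi$ from the normalized periods, and this we do not prove.

\paragraph{\S3}
We regard $\Qb$ as a subfield of $\CC$. Let $B$ be an abelian variety over $\Qb$ with multiplication by a CM field $E$ of degree $2\dim B$. Let $\Phi$ be its type, the set of embeddings through which $E$ acts on the Lie algebra. For each embedding $\tau$ of $E$ take a nonzero class $\eta_\tau\in H^1_{\mathrm{dR}}(B/\Qb)$ on which $E$ acts through $\tau$. Its integral over a nonzero rational cycle $\gamma$ is nonzero, and is well defined in the $\Q$-vector space $\CC^\times/\Qb^\times$. Define a function on $\mathrm{Gal}(\Qb/\Q)$ by
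\[
 \phi_{\Phi,\tau}(s)=\tfrac12\quad\text{if }s\tau\in\Phi,\qquad
 \phi_{\Phi,\tau}(s)=-\tfrac12\quad\text{otherwise},
\]
and let $\cS$ be the $\Q$-span of these functions, for all $E,\Phi,\tau$. The monomial relations of Shimura (\textit{J.\ Math.\ Soc.\ Japan} 31, 1979) and Deligne (\textit{Hodge cycles on abelian varieties}, Lecture Notes in Math.\ 900) say that there is a $\Q$-linear map
\[
 \per:\cS\longrightarrow\CC^\times/\Qb^\times,\qquad
 \per(\phi_{\Phi,\tau})=\frac1{\sqrt\pi}\int_\gamma\eta_\tau .
\]
Indeed, suppose that $2j$ of the functions have sum zero. The tensor product of the corresponding Betti eigenvectors then has type $(j,j)$, as have all its conjugates, so it is a $\Qb$-linear combination of Hodge classes. By Deligne's theorem the product of the $2j$ periods is an algebraic multiple of $\pi^j$. Since $\phi_{\Phi,\bar\tau}=-\phi_{\Phi,\tau}$, this covers all linear relations.

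\paragraph{\S4}
Now let $F\subset\Qb$ be a Galois CM field of degree $2f\ge4$, with ring of integers $\cO$; from here on $\tau$ runs over its $2f$ embeddings. Choose a CM type $\Phi_0$ and $\sigma\in\Phi_0$, and let $\Phi_1$ be obtained from $\Phi_0$ by replacing $\sigma$ with $\bar\sigma$. For $j=0,1$ let $B_j=\CC^{\Phi_j}/\cO$, defined over $\Qb$, and let $\gamma_j$ be the cycle $1\in\cO$. Choose a basis of eigenvectors $\epsilon_{j,\tau}$ of the de Rham homology of $B_j$ over $\Qb$, and write
\[
 \gamma_j=\sum_\tau p_{j,\tau}\,\epsilon_{j,\tau},\qquad
 \theta_\tau=\frac{p_{0,\tau}}{p_{1,\tau}},\qquad
 \theta=(\theta_\tau)\in(\CC^\times)^{2f}.
\]
The class of $\theta_\tau$ is $\per(\phi_{\Phi_0,\tau}-\phi_{\Phi_1,\tau})$. The function in parentheses is $1$ where $s\tau=\sigma$, is $-1$ where $s\tau=\bar\sigma$, and vanishes elsewhere. These functions span the space $\cS_F$ of all rational-valued functions on $\mathrm{Gal}(F/\Q)$ that change sign under complex conjugation. This space has dimension $f$, and every finite subset of $\cS$ lies in some $\cS_F$. Our task is to show that the transcendence degree $r$ of $\Q(\theta)$ is at least $f$.

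We shall map $B_0$ and $B_1$ into the members of a family of abelian varieties over a ball quotient of large dimension. On the de Rham homology bundle of the family we construct an algebraic function that is very small on every integral cycle of length $O(N)$. Its values on the sum of the images of $\gamma_0$ and $\gamma_1$ are polynomials in $\theta$. Their Galois conjugates are values of the same kind, and so are equally small. The main work, in \S\S10--16, is to show that these polynomials have no common zero.

Several ingredients are borrowed. Auxiliary functions on the modular curve were evaluated at isogenous points by Barr\'e-Sirieix, Diaz, Gramain and Philibert (\textit{Invent.\ Math.}\ 124, 1996) and, for CM periods, by Andr\'e (\textit{J.\ reine angew.\ Math.}\ 476, 1996). The homomorphisms we use are of the kind that define the special cycles of Kudla and Rapoport. The argument of \S\S14--15 is that of Philippon's zero estimates (\textit{Bull.\ Soc.\ Math.\ France} 114, 1986) and Faltings's product theorem (\textit{Ann.\ of Math.}\ 133, 1991). Lelong's inequality was brought into transcendence theory by Bombieri and Lang. The passage from small polynomials without common zeros to algebraic independence goes back to Philippon (\textit{Publ.\ Math.\ IH\'ES} 64, 1986) and Brownawell.

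\paragraph{\S5}
Put
\[
 n=20f^2,\qquad m=2fn .
\]
Choose a real $a_0\in\cO$ that is negative under $\sigma,\bar\sigma$ and positive under the other embeddings. On $\Lambda=\cO^{n+1}$ take the hermitian form
\[
 h(v,w)=a_0v_0\bar w_0+v_1\bar w_1+\dots+v_n\bar w_n .
\]
The space $V=\Lambda\otimes_\Z\CC$ is the sum of eigenspaces $V_\tau=\CC^{n+1}$, and we write $v_\tau$ for the components of $v$. There are perfect bilinear pairings $V_\tau\times V_{\bar\tau}\to\CC$ with $\langle v_\tau,w_{\bar\tau}\rangle=\tau h(v,w)$ for $v,w\in\Lambda$.

The unit ball $\BB\subset\CC^n$ parametrizes the negative lines $l_z=\CC\cdot(|\sigma a_0|^{-1/2},z)$ of $V_\sigma$. Let $l_z^\circ\subset V_{\bar\sigma}$ be the annihilator of $l_z$. To $z$ belongs an abelian variety $A_z$ with an action of $\cO$, with homology $\Lambda$, and with Lie algebra
\begin{equation}\label{lie}
 V\Big/\Bigl(l_z\oplus l_z^\circ\oplus\bigoplus_{\tau\notin\Phi_0\cup\{\bar\sigma\}}V_\tau\Bigr).
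\end{equation}
If $\Tr_{F/\Q}(\delta_0x\bar y)$ is a Riemann form of $B_0$, then $\Tr_{F/\Q}(\delta_0h)$ defines a polarization $\lambda$ of $A_z$.

Let $\Delta$ be the group of $\cO$-linear isometries of $\Lambda$ congruent to $1$ modulo $3$. It acts freely on $\BB$. The quotient $M=\Delta\backslash\BB$ is compact, because $f\ge2$ makes $h$ definite at some place. It is a connected component of the fine moduli scheme of such polarized abelian varieties with $\cO$-action and level $3$ structure (Shimura, \textit{Ann.\ of Math.}\ 78, 1963; Kottwitz, \textit{J.\ Amer.\ Math.\ Soc.}\ 5, 1992, \S\S5 and 8). So $M$ is a smooth projective variety, and it is defined, together with the family $(A_x)_{x\in M}$, over a number field $k\supset F$. We enlarge $k$ so that the $B_j$, their endomorphisms, their homomorphisms to their duals and the $\epsilon_{j,\tau}$ are defined over $k$, and the $B_j$ have good reduction everywhere. We take the $\epsilon_{j,\tau}$ integral.

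Let $\cH=\bigoplus\cH_\tau$ be the bundle of first de Rham homology groups over $M$. Its Gauss--Manin connection is defined over $k$, and over $\BB$ its horizontal sections are the constant vectors of $V$. Let $\cT$ be the $\bar\sigma$-part of the bundle of Lie algebras, a line bundle with fibre $V_{\bar\sigma}/l_z^\circ$. Its dual $\cL$ has fibre $l_z$. It is ample, since $-\log(1-|z|^2)$ is strictly plurisubharmonic.

\paragraph{\S6}
By a \textit{triple} $y=(x,\iota_1,\iota_0)$ we mean a point $x\in M(\CC)$ together with two $\cO$-linear homomorphisms $\iota_j:B_j\to A_x$, where $\iota_1\ne0$. Lift $x$ to $z\in\BB$ and put $v=\iota_1\gamma_1$, $w=\iota_0\gamma_0$. By \eqref{lie}, the triples at $x$ correspond exactly to the pairs $v,w\in\Lambda$ with
\begin{equation}\label{pair}
 v\ne0,\qquad v_\sigma\in l_z,\qquad h(w,v)=0 .
\end{equation}
In particular $v$ determines $z$, and $A_x$ is isogenous to $B_1\times B_0^n$.

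Let $N$ be a large integer. We say that $y$ has \textit{size at most $N$} if $v$ and $w$ have length at most $N$ in the metric defined by $\lambda$. The letters $c$ and $C$ will denote positive constants, which may change from line to line. They never depend on $N$, nor on the point $t$ introduced in \S9.

Fix $\rho_0<1$ such that the ball $|z|\le\rho_0$ maps onto $M$. Over this ball the metrics are uniformly comparable with a fixed norm $|\cdot|$ on $V$, so there are at most $CN^{4f(n+1)}$ triples of size at most $N$. The lengths of $v$ and $w$ depend only on the classes $\iota_j^*\lambda$ in the N\'eron--Severi groups of the $B_j$, and these classes are fixed by $\mathrm{Aut}(\CC/k)$. Therefore \textit{the triples of size at most $N$ are permuted by $\mathrm{Aut}(\CC/k)$, and each is defined over an extension of $k$ of degree at most $CN^{4f(n+1)}$.}

\paragraph{\S7}
Let $\cY$ be the total space of $\cH\oplus\cH$, and put $\epsilon_j=\sum_\tau\epsilon_{j,\tau}$. A triple gives a point $(x,\iota_1\epsilon_1,\iota_0\epsilon_0)$ of $\cY$, which we also call $y$. We estimate the value at $y$ of a fixed regular function $g$ on $\cY$, defined over $k$.

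Let $s$ be any automorphism of $\CC$. The conjugate triple lies over one of the finitely many conjugates of $M$, each of which is compact. The class $\iota_j^*\lambda$ has coordinates $O(N^2)$ in a fixed basis of the N\'eron--Severi group, and so has its conjugate in the conjugate basis. Hence the conjugate of $\iota_j\epsilon_j$ has length $O(N)$ in the metric of the conjugate polarization. As $g$ is a polynomial on the fibres, $|s(g(y))|\le N^C$.

For the denominators, let $\mathfrak M$ be the stack over $\cO_k$ of abelian schemes of dimension $f(n+1)$ with a polarization of degree $\deg\lambda$ and an action of $\cO$ on which the Rosati involution is complex conjugation. It is of finite type, being finite over the stack of polarized abelian schemes. Let $\mathfrak Y$ be the total space of two copies of the de Rham homology over $\mathfrak M$. The map $\cY\to\mathfrak Y_k$, which forgets the level structure, is finite \'etale. So $g$ satisfies a monic equation whose coefficients are regular on $\mathfrak Y_k$; we extend them by zero to the components not met by $\cY$. Since $\mathfrak Y$ is of finite type, these coefficients extend to $\mathfrak Y$ after multiplication by an integer $q\ge1$.

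Now $A_x$ has complex multiplication, and so has good reduction everywhere over some number field (Serre and Tate, \textit{Ann.\ of Math.}\ 88, 1968). The polarization, the action of $\cO$ and the $\iota_j$ extend to the N\'eron models. Thus $y$ gives an integral point of $\mathfrak Y$. We conclude that \textit{there are $q$ and $C$, depending on $g$, such that for every triple of size at most $N$ the number $q\,g(y)$ is an algebraic integer whose conjugates all have modulus at most $N^C$.}

\paragraph{\S8}
Let $\cX$ be the fibre product over $M$ of the $2f$ bundles of lines $\PP(\cH_\tau)$. Thus
\[
 \cX(\CC)=\Delta\backslash(\BB\times\PP),\qquad \PP=\prod_\tau\PP(V_\tau),\qquad\dim\PP=m .
\]
We call the images of the sets $\BB\times\{\text{point}\}$ the \textit{leaves}. Choose a power $\omega=\cL^\kappa$ so high that $\omega$ is very ample on $M$, that $\xi=\omega\otimes\cO(1,\dots,1)$ is very ample on $\cX$, and that the Atiyah bundle of $\cL$, twisted by $\omega$, is generated by its sections. Put
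\[
 \cR=\bigoplus_{D,L\ge0}\cR_{D,L},\qquad \cR_{D,L}=H^0(\cX,\omega^D\otimes\xi^L).
\]
Both bundles are generated by their sections, so by Zariski's theorem $\cR$ is a finitely generated $k$-algebra. We fix bihomogeneous generators $R_1,\dots,R_l$ of nonzero bidegree.

An element $P$ of $\cR_{D,L}$ is a regular function on the total space of $\cT\oplus\cH$, homogeneous of degree $\kappa(D+L)$ on $\cT$ and of degree $L$ on each $\cH_\tau$. The given generator of $l_z$ trivializes $\cT$ over $\BB$. Then $P$ becomes a function $P(z,u)$, holomorphic in $z\in\BB$ and polynomial in $u\in V$. The \textit{order} of $P$ at a point $(z,([u_\tau])_\tau)$ will always mean the order of vanishing of $P(\cdot,u)$ at $z$, that is, the order along the leaf.

A section of the twisted Atiyah bundle is a vector field on the total space of $\cT$, homogeneous of degree $\kappa$. The Gauss--Manin connection lifts it to $\cT\oplus\cH$. A basis of sections thus gives finitely many $k$-derivations $\partial_i$ of $\cR$, which send $\cR_{D,L}$ to $\cR_{D+1,L}$ and have the form
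\begin{equation}\label{der}
 \partial_iP=\sum_{j=1}^n c_{ij}(z)\frac{\partial P}{\partial z_j}+(D+L)\,c_i(z)P .
\end{equation}
Here the coefficients are holomorphic on $\BB$, and $(c_{ij})$ has rank $n$ everywhere. We write $\partial^\alpha$ for a word of length $|\alpha|$ in these derivations. By induction on $S$, \textit{$P$ has order at least $S$ at a point if and only if all $\partial^\alpha P$ with $|\alpha|<S$ vanish there.}

\paragraph{\S9}
We now fix the parameters
\begin{equation}\label{par}
 L=\bigl\lceil N^{2-1/(2f)}\bigr\rceil,\qquad D=N^{4f(n+1)},\qquad
 S=(n+m+2)D,\qquad T=N^{2f-2}D .
\end{equation}
Note that $L^m=o(D)$ and $D\log N=o(T)$.

Let $t=(t_\tau)$ be any point of $(\CC^\times)^{2f}$. For a triple $y$, let $X_y(t)$ be the point of $\cX$ over $x$ given by the vectors
\begin{equation}\label{vec}
 \iota_1\epsilon_{1,\tau}+t_\tau\,\iota_0\epsilon_{0,\tau}=\frac{u_\tau}{p_{1,\tau}},
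 \qquad\text{where}\quad u_\tau=v_\tau+\frac{t_\tau}{\theta_\tau}\,w_\tau .
\end{equation}
These vectors are nonzero, because \eqref{pair} gives
\begin{equation}\label{nz}
 \langle u_\tau,v_{\bar\tau}\rangle=\tau h(v,v)\ne0 .
\end{equation}
For $t=\theta$ the $u_\tau$ are the components of the integral cycle $v+w$.

Let $I_t\subset\cR_{D,L}\otimes_k\CC$ be the space of sections that have order at least $S$ at $X_y(t)$ for every triple $y$ of size at most $N$. We need a lower bound for its codimension. Until the end of \S16 we work over $\CC$.

\paragraph{\S10}
Let $Z$ be an irreducible closed subvariety of $\cX$. Let $d$ be the dimension of its image in $M$, and put
\[
 d'=\dim Z-d,\qquad \delta(Z)=\omega^d\cdot\xi^{d'}\cdot Z\ge1 .
\]
At a general point of $Z$, let $n-\nu$ be the dimension of the intersection of the tangent spaces of $Z$ and of the leaf. This intersection maps injectively to the tangent space of the image, so $\nu\ge n-d$. We call $Z$ \textit{horizontal} if $\nu=n-d$.

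Suppose that this is the case, and let $\tilde Z$ be an irreducible analytic component of the inverse image of $Z$ in $\BB\times\PP$. Its projection $Y$ to $\BB$ is a closed irreducible analytic set of dimension $d$. Near a general point, the two projections of $\tilde Z$ have constant ranks $d$ and $d'$, so that $\tilde Z$ is locally the product of its two images. The second image is an open part of an irreducible component $Z_0\subset\PP$ of a fibre. By irreducibility,
\[
 \tilde Z=Y\times Z_0,\qquad\dim Z_0=d' .
\]
The stabilizer $\Delta'$ of $\tilde Z$ in $\Delta$ preserves $Y$ and $Z_0$. It acts cocompactly on $\tilde Z$, and hence on $Y$, because $\cX$ is compact and only finitely many translates of $\tilde Z$ meet a given compact set.

\paragraph{\S11}
Suppose further that $d\ge1$ and that $Z$ contains a point $X_y(t)$. Choose $\tilde Z$ through a lift $(z,([u_\tau]))$ of this point. Let $U\subset V_\sigma$ be the span of the lines belonging to $Y$. It contains $v_\sigma$ and has signature $(d_1,1)$, with $d_1\ge d$. Its negative lines form a ball $\BB_U$ containing $Y$. Let $H$ be the Zariski closure of $\Delta'$ in $\mathrm{GL}(\Lambda\otimes\Q)$. It is defined over $\Q$ and preserves $U$ and $Z_0$.

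We first show that the identity component of $H(\R)$ maps onto $\mathrm{PU}(U)$. A proper connected Lie subgroup of $\mathrm{PU}(U)$ either fixes a boundary point of $\BB_U$ or preserves a proper totally geodesic submanifold, possibly a point. After an isometry, such a submanifold is the intersection of the ball with a real linear subspace (Chen and Greenberg, \textit{Hyperbolic spaces}, in \textit{Contributions to Analysis}, 1974, \S\S2.5 and 4.4). Moreover, a nontrivial subgroup of $\Delta'$ that fixes a boundary point preserves a geodesic of $\BB_U$. Indeed, the nontrivial elements of the cocompact group $\Delta$ are loxodromic, and by discreteness two of them with a common fixed point have the same axis.

So if the assertion failed, a subgroup of finite index in $\Delta'$ would preserve the intersection of $\BB_U$ with a proper real linear subspace. By cocompactness, $Y$ would stay within bounded hyperbolic distance of it. Take a nonzero complex linear form whose real part vanishes on that subspace. This real part tends to $0$ as one approaches the boundary within $Y$. By the maximum principle the form is constant on $Y$, which contradicts the definition of $U$.

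The Lie algebra $\mathfrak h$ of $H(\R)$ lies in $\mathfrak{su}(U)\oplus\mathfrak k$ with $\mathfrak k$ compact, since $h$ is definite on $U^\perp$ and at all other places. It maps onto the simple algebra $\mathfrak{su}(U)$, so $\mathfrak h\cap\mathfrak{su}(U)$ is an ideal of that algebra. If this ideal were zero, $\mathfrak h$ would embed in $\mathfrak k$ and could have no noncompact simple quotient. Hence $\mathfrak h\supset\mathfrak{su}(U)$. It follows that $H(\CC)$ contains $\mathrm{SL}(U)$, acting naturally on $U$, dually on $\bar U\subset V_{\bar\sigma}$, and trivially on the annihilators of these two spaces and on the other $V_\tau$.

Given $\tau\in\Phi_0$, choose $s\in\mathrm{Aut}(\CC)$ with $s\sigma=\tau$, and let it act on $V=\Lambda\otimes\CC$ through the second factor. As $H$ is defined over $\Q$, it also contains $\mathrm{SL}(sU)$, which acts only on $V_\tau\oplus V_{\bar\tau}$. We have $v_\tau\in sU$ and $v_{\bar\tau}\in s\bar U$. So \eqref{nz} shows that $u_\tau$ and $u_{\bar\tau}$ have nonzero components in $sU$ and $s\bar U$. The orbit of $([u_\tau],[u_{\bar\tau}])$ therefore maps onto an orbit of $\mathrm{SL}(sU)$ in the product of $\PP(sU)$ and its dual. Such an orbit has dimension at least $2d_1-1$. The product of the $f$ orbits lies in $Z_0$, and so $d'\ge f(2d-1)$. The case $d=0$ being trivial, \textit{every horizontal variety through a point $X_y(t)$ satisfies}
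\begin{equation}\label{mono}
 2fd\le d'+f .
\end{equation}

\paragraph{\S12}
Next we exhibit many triples. Fix $\rho>0$ such that the closed ball $|z|\le2\rho$ lies in $\BB$ and maps injectively to $M$. Identify $\cO^n$ with $\Z^m$. For a small constant $c_1$ consider the pairs
\[
 v=(\lceil c_1N\rceil,v'),\qquad w=(0,w'),\qquad h(w,v)=0,
\]
where the coordinates of $v',w'\in\Z^m$ have modulus at most $c_1^2N$. If $c_1$ is small enough, $v_\sigma$ spans a negative line, which belongs to a point $z_v$ with $|z_v|<\rho$, and the pair gives a triple of size at most $N$. We call these the \textit{selected pairs}, and their points $X_y(t)$ the \textit{selected points}.

There are at least $cN^m$ choices of $v'$. For each of them, $h(w,v)$ takes at most $CN^{4f}$ values as $w'$ runs through $[0,c_1^2N]^m\cap\Z^m$. Subtracting vectors that give the most frequent value, we obtain at least $cN^{m-4f}$ solutions $w'$. Hence
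\begin{equation}\label{many}
 \text{the number of selected pairs is at least } cN^{2m-4f}.
\end{equation}
A nonzero element of $\cO$ whose conjugates are $O(N)$ has norm at least $1$, so its image under $\sigma$ has modulus at least $cN^{1-f}$. Therefore the points $z_v$ of different vectors $v$ are at least $cN^{-f}$ apart.

\paragraph{\S13}
Let us count the selected pairs whose points lie on a horizontal variety $Z$. Over the ball $|z|<2\rho$, the variety $Z$ is the union of finitely many distinct products $Y_i\times Z_i$ as in \S10. Let $\mathrm{vol}\,Y_i$ be the euclidean volume of the part of $Y_i$ in that ball, a point having volume $1$. Let $\deg Z_i$ be the degree in the Segre embedding of $\PP$. Over the closed ball, fixed K\"ahler forms representing $\omega$ and $\xi$ dominate constant multiples of the euclidean form and of the Fubini--Study form of $\PP$, respectively. Hence
\[
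 \sum_i\mathrm{vol}\,Y_i\cdot\deg Z_i\le C\delta(Z).
\]

By Lelong's inequality, an analytic set of pure dimension $d$ through the centre of a ball of radius $\varepsilon$ has volume at least $\pi^d\varepsilon^{2d}/d!$ in that ball. By the separation found in \S12, $Y_i$ contains at most $CN^{2fd}\,\mathrm{vol}\,Y_i$ of the points $z_v$.

Fix $v$. In the chart $\CC^m$ of $\PP$ where all initial coordinates are nonzero, the point $([u_\tau])$ has coordinates
\[
 \bigl(v'_\tau+t_\tau\theta_\tau^{-1}w'_\tau\bigr)\big/\lceil c_1N\rceil .
\]
Since no $t_\tau$ vanishes, this is an invertible affine function of $w'\in\Z^m\otimes\CC$. In the coordinates $w'$, the part of $Z_i$ in the chart is empty or is an affine variety of dimension $d'$. Its degree is at most $\deg Z_i$, because affine linear functions come from sections of $\cO(1,\dots,1)$. Such a variety contains at most $G^{d'}\deg Z_i$ points of a grid with $G$ values in each coordinate; this follows by induction, on cutting each component by the level sets of a coordinate that is not constant on it. So at most $CN^{d'}\deg Z_i$ vectors $w$ occur with the given $v$.

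We multiply the two bounds, sum over $i$ and use \eqref{mono}. It follows that \textit{the number of selected pairs whose points lie on a horizontal variety $Z$ is at most}
\begin{equation}\label{count}
 C\,\delta(Z)\,N^{2d'+f}.
\end{equation}

\paragraph{\S14}
For $1\le j\le n+m+2$ let $W_j$ be the set of points of $\cX$ at which every member of $I_t$ has order at least $jD$. By \S8 these sets are Zariski closed. They decrease, and the last contains all selected points. Through a selected point choose an irreducible component of the last set, then a component of the preceding set that contains it, and so on. Since $\dim\cX=n+m$, two consecutive members of this chain coincide. Thus every selected point lies on a variety $Z$ which, for some $j$, is an irreducible component of $W_j$ and is contained in $W_{j+1}$. We call these finitely many varieties \textit{stable}.

For such a $j$, consider the linear system spanned by the products $g\,\partial^\alpha P$, where $P\in I_t$, $|\alpha|<jD$, and $g$ is a section of $\omega^{jD-|\alpha|}$. Its members belong to the very ample class
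\[
 \Theta=(j+1)D\,\omega+L\,\xi .
\]
Its base scheme has support $W_j$, and every member has order at least $D$ at each point of $Z$. Let $\mu_Z$ be the length of the base scheme at the generic point of $Z$.

At a general closed point of $Z$, the variety $Z$ is smooth and the base scheme is Cohen--Macaulay. So $\mu_Z$ is also the length of the intersection of the base scheme with any smooth germ through that point which is transversal to $Z$ and of complementary dimension. By the definition of $\nu$, the germ can be chosen to contain a submanifold of the leaf of dimension $\nu$. On this submanifold all the equations vanish to order $D$. Hence
\[
 \mu_Z\ge\binom{D+\nu-1}{\nu}\ge cD^\nu .
\]

\paragraph{\S15}
For the components $Z$ of $W_j$ of any one codimension $i$ we have B\'ezout's inequality
\[
 \sum_Z\mu_Z\,\Theta^{\dim Z}\cdot Z\le\Theta^{n+m}.
\]
To see this, intersect $i$ general members of the system in succession, discarding before each step the components that lie in $W_j$. The discarded components contain none of the $Z$, and each $Z$ appears at the end with multiplicity at least $\mu_Z$.

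Since $\omega^{n+1}=0$ and $L\le D$, the right side is at most $CD^nL^m$. Since $\omega$ and $\xi$ are nef, we have $\Theta^{\dim Z}\cdot Z\ge D^dL^{d'}\delta(Z)$. Summing over $i$ and $j$ gives
\begin{equation}\label{bez}
 \sum_{Z\text{ stable}}D^{\nu+d-n}L^{d'}\delta(Z)\le CL^m .
\end{equation}
As $L^m=o(D)$, every stable variety has $\nu=n-d$ and is horizontal.

Suppose that every stable variety had $m-d'\ge10f^2+1$. By \eqref{count} and \eqref{bez}, the number of selected pairs would be at most
\[
 C\max_Z L^{m-d'}N^{2d'+f}
 \le CN^{2m+f}\Bigl(\frac{L}{N^2}\Bigr)^{10f^2+1}
 \le CN^{2m-4f-1/(2f)} .
\]
For large $N$ this contradicts \eqref{many}. Therefore \textit{some stable variety has $d'\ge m-10f^2$.}

\paragraph{\S16}
Take such a variety, and a fibre of it of dimension $d'$ over a point $x\in M$. Every member of $I_t$ has order at least $D$ at all points of this fibre. As $\xi$ is very ample, there are $\binom{L+d'}{d'}$ sections $P_i$ of $\xi^L$ whose restrictions to the reduced fibre are linearly independent. Choose sections $g_0,\dots,g_n$ of $\omega$ such that $g_0(x)\ne0$ and $g_1/g_0,\dots,g_n/g_0$ are local coordinates centred at $x$. Form the products
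\[
 g_0^{b_0}g_1^{b_1}\cdots g_n^{b_n}P_i,\qquad b_0+\dots+b_n=D,\quad b_0\ge1 .
\]
In a nontrivial linear combination of them, consider the terms with $b_1+\dots+b_n$ least. At some point of the fibre they give a nonzero leading form along the leaf, of degree less than $D$. So the products are linearly independent modulo $I_t$. Since $(2-\frac1{2f})(m-10f^2)=(4f-1)(n-5f)$, we have proved that \textit{for all large $N$ and all $t\in(\CC^\times)^{2f}$,}
\begin{equation}\label{rank}
 \operatorname{codim}I_t\ge cD^nL^{m-10f^2}\ge cD^nN^{(4f-1)(n-5f)} .
\end{equation}

\paragraph{\S17}
We can now construct the auxiliary function. Fix radii $\rho_0<\rho_1<\rho_2<1$. Fix $C_1$ so that $|v+w|\le C_1N$ for every triple of size at most $N$, lifted to $|z|\le\rho_0$. Call $u\in\Lambda$ \textit{short} if $|u|\le C_1N$. There are at most $CN^{2f(n+1)}$ short vectors.

The monomials in $R_1,\dots,R_l$ of bidegree $(D,L)$ span $\cR_{D,L}$. There are at most $N^C$ of them, and each has modulus at most $e^{CD\log N}$ when $|z|\le\rho_2$ and $u$ is short. Given $t$, choose among them a basis of the quotient by $I_t$. Form all combinations of this basis with integer coefficients between $0$ and $e^D$. By \eqref{rank}, their number is at least
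\[
 \exp\bigl(cD^{n+1}N^{(4f-1)(n-5f)}\bigr).
\]

To each combination attach the list of its Taylor coefficients at $z=0$ of degree less than $T$, for all short $u$. The list has at most $CT^nN^{2f(n+1)}$ entries, each of modulus at most $e^{CT}$. We divide the range of each entry into squares of diameter $e^{-T}$. The number of resulting cells is at most
\[
 \exp\bigl(CT^{n+1}N^{2f(n+1)}\bigr)=\exp\bigl(CD^{n+1}N^{(4f-2)(n+1)}\bigr).
\]
For $n=20f^2$ we have
\[
 (4f-1)(n-5f)-(4f-2)(n+1)=f+2>0 .
\]
So two combinations fall in the same cell. Let $P_t$ be their difference.

For short $u$ and $|z|\le\rho_1$, the terms of $P_t(z,u)$ of degree less than $T$ contribute at most $T^ne^{-T}$. By Cauchy's inequality on lines through the origin, the other terms contribute at most $(\rho_1/\rho_2)^Te^{CD\log N}$. Thus \textit{for every $t$ there is $P_t\in\cR_{D,L}$ outside $I_t$, a polynomial in the $R_i$ with integer coefficients of modulus at most $e^D$, such that}
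\begin{equation}\label{small}
 |P_t(z,u)|\le e^{-cT}\qquad\text{for all }|z|\le\rho_1\text{ and all short }u .
\end{equation}

\paragraph{\S18}
Let $P$ be any one of the finitely many sections so obtained. Let $|\alpha|<S$, and let $y$ be a triple of size at most $N$. The image of $\iota_1\epsilon_{1,\bar\sigma}$ in $\cT$ is nonzero, because $h(v,v)\ne0$. Evaluate $\partial^\alpha P$ at this vector of $\cT$ and at the vectors \eqref{vec} of the $\cH_\tau$, now treating the $t_\tau$ as indeterminates. The result is a polynomial
\[
 Q=Q_{P,\alpha,y}\in\Qb[(t_\tau)],
\]
of degree at most $L$ in each variable. Since $P_t\notin I_t$, it follows from \S8 that these polynomials have no common zero in $(\CC^\times)^{2f}$.

Lift $x$ to $|z|\le\rho_0$. By \eqref{vec} and homogeneity,
\[
 Q(\theta)=(\partial^\alpha P)(z,v+w)\cdot\zeta^{\kappa(D+L+|\alpha|)}\prod_\tau p_{1,\tau}^{-L},
\]
where $\zeta=O(N)$ is the coordinate of the vector of $\cT$. We apply Cauchy's inequality to \eqref{der} repeatedly, shrinking the radius by $(\rho_1-\rho_0)/S$ each time. Each derivation costs a factor at most $CS$, and $(CS)^S\le e^{CD\log N}$. As $v+w$ is short, \eqref{small} gives
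\begin{equation}\label{Qsmall}
 |Q(\theta)|\le e^{-cT}.
\end{equation}
The section $\partial^\alpha P$ is defined over $k$. So the conjugates of $Q_{P,\alpha,y}$ over $k$ are the polynomials belonging to the conjugate triples. By \S6, \textit{they all satisfy \eqref{Qsmall}, at the same point $\theta$.}

\paragraph{\S19}
Each $\partial_iR_j$ is a fixed polynomial over $k$ in the generators. By induction on $|\alpha|$, the section $\partial^\alpha P$ is a polynomial of degree at most $CD$ in the generators. Its coefficients have a common denominator at most $C^D$, and under every embedding of $k$ the sum of their moduli is at most $e^{CD}(CD)^S\le e^{CD\log N}$.

When a generator is evaluated as in \S18, it gives a polynomial in $t$ whose coefficients are the values at $y$ of finitely many fixed regular functions $g_i$ on $\cY$. Choose $q$ as in \S7 for all of them, and let $k_y$ be the field generated over $k$ by the $g_i(y)$. After multiplication by a positive integer at most $C^D$, the polynomial $Q$ has integral coefficients in $k_y$, with all conjugates at most $e^{CD\log N}$. We perform this multiplication, which preserves \eqref{Qsmall}.

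By \S6 and \eqref{par} we have $[k_y:k]\le CD$. So $k_y$ has a basis over $k$ consisting of monomials $\mu$ of degree at most $CD$ in the numbers $qg_i(y)$. These monomials are algebraic integers with conjugates at most $e^{CD\log N}$. We replace $Q$ by the polynomials $\Tr_{k_y/k}(\mu Q)$, of which it is a linear combination. The traces are small at $\theta$, because all conjugates of $Q$ over $k$ are.

We have thus obtained \textit{a family of polynomials over $\cO_k$, without common zero in $(\CC^\times)^{2f}$, whose degrees are at most $2fL$, whose coefficients have all conjugates at most $e^{CD\log N}$, and whose values at $\theta$ have modulus at most $e^{-cT}$.}

\paragraph{\S20}
We use the arithmetic Nullstellensatz of D'Andrea, Krick and Sombra (\textit{Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.}\ 46, 2013; arXiv:1103.4561, Theorem 2 with $g=1$). Here the height of an integer polynomial is the logarithm of the largest modulus of a coefficient. Let $\cW$ be an affine variety over $\Q$ of pure dimension $r$. Let $Q_1,\dots,Q_J$ be nonconstant integer polynomials of degree at most $L_1$ and height at most $H_1$, without common zero on $\cW$. Then some nonzero integer is equal on $\cW$ to $\sum G_jQ_j$, where the $G_j$ are integer polynomials with
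\[
 \deg G_j\le CL_1^{r+1},\qquad
 \text{height of }G_j\le C\bigl(L_1^rH_1+L_1^{r+1}\log2J\bigr),
\]
and $C$ depends only on $\cW$ and its ambient space.

Let $\varpi$ be an algebraic integer generating $k$. We take for $\cW$ the Zariski closure over $\Q$ of the point $(\varpi,\theta,1/\prod_\tau\theta_\tau)$. It has pure dimension $r$, the transcendence degree of $\Q(\theta)$. After multiplication by a fixed integer, the polynomials of \S19 become integer polynomials in $\varpi$ and $t$, with $L_1=CL$ and $H_1=CD\log N$. They have no common zero on $\cW$. Indeed, all $t_\tau$ are nonzero on $\cW$, and an automorphism of $\CC$ would carry a common zero to one with first coordinate $\varpi$.

We keep a maximal linearly independent subfamily, so that $J\le L^C$. Its members are nonconstant, since their values at our point have modulus less than $1$. Evaluating the identity at that point gives
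\[
 1\le\exp\bigl(CL^rD\log N-cT\bigr),\qquad\text{that is,}\qquad N^{2f-2}\le CL^r\log N .
\]
If $r\le f-1$, then $L^r\le CN^{2f-2-1/4}$, because $f\ge2$, and the inequality fails for large $N$. Therefore $r\ge f$.

\paragraph{\S21}
Now let $\phi_1,\dots,\phi_j\in\cS$ be linearly independent. Choose $F$ so that they lie in $\cS_F$, and complete them to a basis $\phi_1,\dots,\phi_f$. By the linearity of $\per$, every $\theta_\tau$ is algebraic over the field generated by representatives of $\per(\phi_1),\dots,\per(\phi_f)$. These $f$ numbers thus generate a field of transcendence degree at least $f$. We have arrived at the following result.

\medskip\noindent
\textbf{Theorem.} \textit{If $\phi_1,\dots,\phi_j\in\cS$ are linearly independent over $\Q$, then $\per(\phi_1),\dots,\per(\phi_j)$ are algebraically independent over $\Qb$. In particular, normalized periods $\pi^{-1/2}\int_\gamma\eta_\tau$ of any CM abelian varieties are algebraically independent if and only if the corresponding functions $\phi_{\Phi,\tau}$ are linearly independent.}

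\paragraph{\S22}
Let $A\ne0$ be an abelian variety over $\Qb$ with complex multiplication. It is isogenous to a product of varieties as in \S3; let $\phi_i$ be the functions belonging to all their eigenclasses $\eta_i$. The rational character group of $\MT(A)$ is the span of the functions $\frac12+\phi_i$. This is the direct sum of the constants and the span of the $\phi_i$. Hence \textit{the periods of $A$, divided by $\sqrt\pi$, have transcendence degree $\dim\MT(A)-1$.} By the Riemann relations, $\pi$ belongs to the field generated over $\Qb$ by the periods. So \textit{that field has transcendence degree $\dim\MT(A)-1$ or $\dim\MT(A)$.}

Suppose next that a class in $H^{2j}(A,\Q)$ lies in $H^{2j}_{\mathrm{dR}}(A/\Qb)$ after multiplication by $(2\pi i)^j$. Expand it over $\Qb$ in exterior products of Betti eigenvectors. For each product that occurs, comparison with the basis of products of the $\eta_i$ gives $\per(\sum\phi_i)=1$, the sum being over the $2j$ factors. By the theorem $\per$ is injective, so this sum is zero and the product has type $(j,j)$. Thus \textit{every such class is a Hodge class.} The form of the period conjecture studied by Bost and Charles (\textit{J.\ reine angew.\ Math.}\ 714, 2016) asks that the class be algebraic. For CM abelian varieties it is therefore reduced to the Hodge conjecture, a proof of which in this case is announced by OpenAI (preprint, September 2026). Nothing in this paper depends on that preprint.

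\paragraph{\S23}
We pass to the Eulerian integrals. For $a\in\Q/\Z$, $a\ne0$, and $s\in\mathrm{Gal}(\Qb/\Q)$, define $a_s$ by $s(e^{2\pi ia})=e^{2\pi ia_s}$ and $0<a_s<1$. Put
\[
 \beta_a(s)=\tfrac12-a_s,\qquad G(a)=\frac{\Gamma(a)}{\sqrt{2\pi}}\in\CC^\times/\Qb^\times,
\]
and let $\beta_0=0$, $G(0)=1$. By \S4, applied to a cyclotomic field, $\beta_a\in\cS$.

If $a$, $b$ and $a+b$ are nonzero, then $\Gamma(a)\Gamma(b)/\Gamma(a+b)$ is the period, for the identity embedding, of a CM factor of a Fermat Jacobian whose type is given by $a_s+b_s<1$ (Gross, with Rohrlich's appendix, \textit{Invent.\ Math.}\ 45, 1978). The function of this type is $\beta_a+\beta_b-\beta_{a+b}$. Hence
\[
 \frac{G(a)G(b)}{G(a+b)}=\per(\beta_a+\beta_b-\beta_{a+b}).
\]
This also holds if $a+b=0$, by the reflection formula, and trivially if $a$ or $b$ is zero. So $a\mapsto G(a)/\per(\beta_a)$ is a homomorphism from a torsion group to a torsion-free group, and therefore
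\[
 G(a)=\per(\beta_a).
\]
By the theorem of Koblitz and Ogus (appendix to Deligne, \textit{Proc.\ Sympos.\ Pure Math.}\ 33, part 2, 1979), all $\Q$-linear relations among the $\beta_a$ follow from
\[
 \beta_a+\beta_{-a}=0,\qquad \sum_{jb=a}\beta_b=\beta_a\quad(j\ge1).
\]
These correspond to the reflection and multiplication formulas. Consequently, \textit{finitely many numbers $\Gamma(a)/\sqrt{2\pi}$ with $a\in\Q\setminus\Z$ are algebraically independent, unless the translation, reflection and multiplication formulas force a nontrivial monomial in them to be algebraic.} For the conjecture of Rohrlich and Lang in this normalization, see Waldschmidt, \textit{Open Diophantine problems} (arXiv:math/0312440, \S3).

\paragraph{\S24}
Some cases deserve to be written out. Let $q\ge3$. The span of the functions $\beta_{j/q}$ on $(\Z/q\Z)^\times$ is stable under translation. For each odd character $\chi$, of conductor $q'$ dividing $q$, the scalar product of $\beta_{1/q'}$ with $\bar\chi$ is a nonzero multiple of $L(0,\chi)\ne0$. So the span consists of all odd functions. Therefore \textit{the numbers $\Gamma(j/q)/\sqrt\pi$ with $0<j<q$ generate a field of transcendence degree exactly $\varphi(q)/2$.}

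Different odd primes have no odd character in common. So \textit{the numbers $\Gamma(j/q)/\sqrt\pi$, where $q$ runs over all odd primes and $0<j<q/2$, are algebraically independent.} The list begins
\[
 \frac{\Gamma(\frac13)}{\sqrt\pi},\quad
 \frac{\Gamma(\frac15)}{\sqrt\pi},\quad\frac{\Gamma(\frac25)}{\sqrt\pi},\quad
 \frac{\Gamma(\frac17)}{\sqrt\pi},\quad\frac{\Gamma(\frac27)}{\sqrt\pi},\quad
 \frac{\Gamma(\frac37)}{\sqrt\pi},\quad\dots
\]

Finally, let $a\ne b$ be rational numbers between $0$ and $1$. Then $\beta_a-\beta_b$ does not vanish at $s=1$, so \textit{$\Gamma(a)/\Gamma(b)$ is transcendental.} In particular, \textit{there is at most one rational $a$ with $0<a<1$ for which $\Gamma(a)$ is algebraic.}

\paragraph{\S25}
We return to the ellipse. Let its semiaxes $a>b>0$ be algebraic, and let $\varepsilon$ be its eccentricity. The perimeter
\[
 \ell=4a\int_0^1\frac{(1-\varepsilon^2x^2)\,\mathrm dx}{\sqrt{(1-x^2)(1-\varepsilon^2x^2)}}
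\]
is a period of a differential of the second kind on the curve $y^2=(1-x^2)(1-\varepsilon^2x^2)$. Suppose that this curve has complex multiplication by the imaginary quadratic field with character $\chi$, and let $u$ represent $\per(\chi/2)$. Expanding the differential in the two eigenclasses gives
\[
 \frac{\ell}{\sqrt\pi}=\alpha u+\frac{\alpha'}{u},
\]
where $\alpha,\alpha'$ are algebraic and not both zero. So $u$ is algebraic over the field generated by $\ell^2/(\pi ab)$.

The characters of different quadratic fields are linearly independent. Therefore \textit{for any number of such ellipses, belonging to different imaginary quadratic fields, the quotients of the squared perimeter by the area are algebraically independent.} In particular their perimeters satisfy no nonzero homogeneous polynomial equation with algebraic coefficients. The same is true of the sums $\ell/(\pi\sqrt{2a^2+2b^2})$ of Euler's series. The first examples have the eccentricities $1/\sqrt2$, $\sqrt2-1$ and $\sin15^\circ$, and belong to $\Q(\sqrt{-1})$, $\Q(\sqrt{-2})$ and $\Q(\sqrt{-3})$.

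\paragraph{\S26}
For the circle the quotient is $4\pi$, and we cannot add it to this list. Our sections are homogeneous in each $\cH_\tau$, so only ratios of periods enter, and $\sqrt\pi$ cancels from them. For the same reason the possible exception in \S24 remains, and the transcendence of $\Gamma(\frac15)$ itself is not proved. Nor does the argument apply to ellipses without complex multiplication.

For the denominator $4$, the relation $\beta_{1/4}+\beta_{3/4}=0$ corresponds to the last formula of Euler's memoir,
\[
 \int_0^1\frac{\mathrm dt}{\sqrt[4]{1-t^4}}=\tfrac14\Gamma(\tfrac14)\Gamma(\tfrac34)=\frac{\pi}{2\sqrt2},
\]
and the theorem reduces to the transcendence of $\Gamma(\frac14)^2/\pi$, which is contained in Chudnovsky's result.
\end{document}
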